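\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ball}{\mathbb B}
\newcommand{\ee}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\title{A Yao--Yao theorem with $2^{d/2+o(d)}$ parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Yao--Yao theorem, in the form due to Lehec, partitions every probability
measure on $\R^d$ that vanishes on hyperplanes into $2^d$ convex cones of equal
measure with a common apex, so that every hyperplane avoids one of the cones.
We show that $2^{d/2+o(d)}$ cones suffice. This matches the lower bound of
Rold\'an-Pensado and Sober\'on. More generally, the number of convex parts
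needed for every hyperplane to avoid $k$ of them is
$(1+k^{2/d})^{d/2}e^{o(d)}$, uniformly in $k$.
\end{abstract}

\section{Introduction}

A \emph{mass} is a Borel probability measure on $\R^d$ that vanishes on every
affine hyperplane. A \emph{convex equipartition} of a mass is a covering of
$\R^d$ by finitely many closed convex sets with disjoint interiors and equal
measure. A hyperplane \emph{avoids} a set if it misses its interior. Let
$N_d(k)$ be the least $N$ such that every mass on $\R^d$ has a convex
equipartition into $N$ parts of which every hyperplane avoids at least $k$.

\paragraph{Previous results.}
Yao and Yao \cite{YY} proved $N_d(1)\le 2^d$ for masses with a continuous
positive density. Lehec \cite{Le} extended this to all masses. The parts are
cones with a common apex, and every closed half-space containing the apex
contains a part. Lehec also showed that a center of symmetry of the mass can
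serve as the apex.

Rold\'an-Pensado and Sober\'on \cite{RS} introduced $N_d(k)$. They proved that
$N_d(2)\le 3\cdot2^{d-1}$, that $N_d(k)/k\to1$ as $k\to\infty$ for fixed $d$,
and that $N_d(1)\ge c\,2^{d/2}$. Manta and Sober\'on \cite{MS} proved
$N_d(k)\le(k+1)2^{d-1}$ and posed the determination of $N_d(k)$ as an open
problem. To my knowledge, the best bounds for $k=1$ have remained
\[ c\,2^{d/2}\le N_d(1)\le 2^d . \]

\paragraph{New results.}
We close the exponential gap. Below, $C$ and $d_0$ are suitable absolute
constants, $d\ge d_0$, and
\[ \Lambda=\exp\bigl(C\,d^{3/4}\log^2 d\bigr)=e^{o(d)} . \]

\begin{Thm}\label{main}
For every mass $\mu$ on $\R^d$ there is a point $o$ with the following
property. For every $\alpha\in(0,\frac12]$ and every integer
$N\ge\Lambda\alpha^{-d/2}$, there is an equipartition of $\mu$ into $N$ convex
polyhedral cones with apex $o$ such that every closed half-space containing $o$
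contains at least
\[ \Lambda^{-1}(1-\alpha)^{d/2}N \]
of the cones. If $\mu$ has a center of symmetry, then $o$ can be taken to be
that center.
\end{Thm}

For $\alpha=\frac12$ this gives the conclusions of Yao--Yao and Lehec described
above, with any number $N\ge 2^{d/2+o(d)}$ of cones in place of $2^d$. The
improvement concerns large $d$, and our cones need not be simplicial. The whole
trade-off in $\alpha$ is sharp up to subexponential factors.

\begin{Thm}\label{Ndk}
For all $k\ge1$,
\[ (1+k^{2/d})^{d/2}\ \le\ N_d(k)\ \le\ \Lambda\,(1+k^{2/d})^{d/2}+1 . \]
In particular, $N_d(1)^{1/d}\to\sqrt2$.
\end{Thm}

The upper bound is the new part. The lower bound is the isoperimetric argument
of \cite{RS}, made explicit for every $k$.

A $\pm1$ matrix has \emph{sign-rank} at most $d$ if its entries are the signs
of nonzero numbers $\ip{x_i}{y_j}$ with $x_i,y_j\in\R^d$. Alon, Pach, Pinchasi,
Radoi\v ci\'c and Sharir \cite{APPRS} deduced from the Yao--Yao theorem that
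such a matrix has a constant submatrix on a $2^{-d-1}$ fraction of the rows and
of the columns; see \cite{BHKR} for a recent account. We obtain the optimal
exponents.

\begin{Cor}\label{rect}
For every $\alpha\in(0,1)$, an $m\times n$ matrix of sign-rank at most $d$ has
a constant submatrix with at least $(2\Lambda)^{-1}\alpha^{d/2}m$ rows and at
least $(2\Lambda)^{-1}(1-\alpha)^{d/2}n$ columns.
\end{Cor}

\paragraph{Method.}
We study a measure $p$ on points together with a measure $q$ on normal vectors.
We compare the mean $P$ of $\ip xy$ with a quantity $F$ that measures its
fluctuation. Once $P$ exceeds $F$ by a small margin, $\ip xy$ is positive on a
large product set. We cut $p$ by hyperplanes and split $q$ correspondingly, so
that $P/F$ grows at the rate at which it grows for spherical caps. A covering
argument then handles all normals, and a rounding lemma makes the measures
exactly equal.

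The good cuts are found by Eldan's stochastic localization \cite{El}, in the
form used by Lee and Vempala \cite{LV}. Driving two localizations by one
Brownian motion is also an idea from \cite{El}. Related couplings appear in the
stochastic proof of a dual form of the functional Santal\'o inequality by
Courtade, Fathi and Mikulincer \cite{CFM}. The apex comes from the radial
isotropic position of Tyler \cite{Ty} and Forster \cite{Fo}, which was used for
a different avoidance theorem in \cite{BHKR}.

\section{Notation}

Throughout, $d$ is sufficiently large and the constants in $O(\cdot)$ are
absolute. We write $\Ball$ for the closed Euclidean unit ball of $\R^d$, and
put
\[ \ee=d^{-1/4},\qquad \tau=d^{-7},\qquad \eta=d^{-20}. \]
For a probability measure $p$ of bounded support, $m(p)$ is its mean,
$\Sigma(p)$ its covariance matrix, and $p_A$ its conditioning on a set $A$.
Push-forward by a map $u$ is written $u_*$. A measure is \emph{diffuse on} an
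affine hyperplane $\Pi\subset\R^d$ if it is carried by $\Pi$ and vanishes on
all proper affine subspaces of $\Pi$.

For probability measures $p,q$ of bounded support, put
\begin{gather*}
F(p,q)=\inf_{T\in GL_d,\ \xi,\zeta\in\R^d}\ \frac12\Bigl(\int|T(x-\xi)|^2dp(x)
 +\int|T^{-\top}(y-\zeta)|^2dq(y)\Bigr),\\
P(p,q)=\ip{m(p)}{m(q)},\qquad \Phi_\rho(p,q)=P(p,q)-\rho F(p,q).
\end{gather*}
For fixed $T$ the best $\xi,\zeta$ are the means. We use four properties of
$F$.
\begin{itemize}
\item[(F1)] $0\le F(p,q)\le\frac12(\tr\Sigma(p)+\tr\Sigma(q))$. For measures on
$\Ball$ this is at most $1-\frac12(|m(p)|^2+|m(q)|^2)$.
\item[(F2)] If $p\ge tp'$ and $q\ge tq'$ with $t\geq0$, then
$F(p,q)\ge tF(p',q')$.
\item[(F3)] If $u(x)=T(x-\xi)/r$ and $v(y)=T^{-\top}(y-\zeta)/s$ with $r,s>0$,
then $F(p,q)=rs\,F(u_*p,v_*q)$.
\item[(F4)] $F(p,q)^2\le d\,\tr(\Sigma(p)\Sigma(q))$.
\end{itemize}
The first three follow from the definition. For (F4), let $S=\Sigma(p)+hI$ and
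$S'=\Sigma(q)+hI$ with $h>0$, and take $T=(S^{1/2}S'S^{1/2})^{1/4}S^{-1/2}$.
Then $TST^\top=T^{-\top}S'T^{-1}=:D$. Hence
$F^2\le(\tr D)^2\le d\tr D^2=d\tr(SS')$, and we let $h\to0$.

\section{Finding one good half-space}

For $a>0$ let
\[ K(a)=2\exp\Bigl(\frac{ad}2+\sqrt{2ad\,\ell}+\ell\Bigr),
   \qquad\text{where }\ell=\log\frac1\eta . \]

\begin{Lem}\label{step}
Let $p,q$ be probability measures on $\Ball$, with $p$ diffuse on $\Pi$. Let
$a,b>0$ and $0<\rho\le2$. There are probability measures $p'\le K(a)p$ and
$q'\le K(b)q$ and a number $\rho'$ such that
\[ \Phi_{\rho'}(p',q')\ge P(p,q)-\rho-O(\eta) \]
and one of the following holds:
\begin{itemize}
\item[\rm(I)] $\rho'=(1+\ee)\rho$;
\item[\rm(II)] $\rho'=\rho+(1-4\ee)\bigl(\sqrt{ab}+\rho\frac{a+b}2\bigr)$, and
$p'=p_H$ for a half-space $H$ of $\Pi$ with $p(H)=1/K(a)$.
\end{itemize}
\end{Lem}

\begin{proof}
\emph{Localization.} Put $\lambda=\sqrt{ad}$. For $t\in[0,1]$ and
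$\theta\in\R^d$, define the probability measure
\[ p^{t,\theta}(dx)=Z(t,\theta)^{-1}
   \exp\bigl(\lambda\ip\theta x-\tfrac12\lambda^2t|x|^2\bigr)\,p(dx), \]
where $Z$ is the normalizing factor. Let $(G_t)$ be a standard Brownian motion
in $\R^d$ and solve
\[ d\theta_t=\lambda\,m(p^{t,\theta_t})\,dt+dG_t,\qquad\theta_0=0. \]
The drift is bounded and Lipschitz, so there is a unique strong solution. Write
$p_t=p^{t,\theta_t}=f_t\,p$. It\^o's formula gives
$df_t(x)=\lambda f_t(x)\ip{x-m(p_t)}{dG_t}$, and hence
\begin{equation}\label{mart}
 m(p_t)=m(p)+\sqrt{ad}\int_0^t\Sigma(p_s)\,dG_s .
\end{equation}
Define $q_t=f'_t\,q$ in the same way, with $b$ in place of $a$ and with
\emph{the same} Brownian motion. Put $F_t=F(p_t,q_t)$. By the It\^o isometry
and (F4),
\begin{equation}\label{gain}
 \E P(p_t,q_t)-P(p,q)=d\sqrt{ab}\int_0^t\E\tr\bigl(\Sigma(p_s)\Sigma(q_s)\bigr)ds
 \ge\sqrt{ab}\int_0^t(\E F_s)^2ds .
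\end{equation}

\emph{Bounding the densities.} We have $\partial_tZ+\frac12\Delta Z=0$, and the
drift of $\theta_t$ is $\nabla\log Z$. By Girsanov's theorem, $\theta_t$ has
density $Z(t,\cdot)$ with respect to $N(0,tI)$. In particular
$\E[1/Z(t,\theta_t)]=1$. Moreover, if $X$ is drawn from $p_t$ given $\theta_t$,
then $X\sim p$ and $\theta_t=\lambda tX+\sqrt t\,g$, with $g$ a standard
Gaussian vector independent of $X$. Thus
\[ \log f_t(X)=\tfrac12\lambda^2t|X|^2+\lambda\sqrt t\,\ip gX
   +\log\bigl(1/Z(t,\theta_t)\bigr). \]
The second term exceeds $\lambda\sqrt{2\ell}$ with probability at most $\eta$,
and the third exceeds $\ell$ with probability at most $\eta$. The same argument
applies to $q_t$. Therefore
\[ \gamma_t=p_t\{f_t>K(a)/2\}+q_t\{f'_t>K(b)/2\}
   \quad\text{satisfies}\quad\E\gamma_t\le4\eta . \]
If $\gamma_t\le\frac12$, let $\tilde p_t,\tilde q_t$ be $p_t,q_t$ conditioned
on the complements of these two sets. Otherwise let $\tilde p_t=p$ and
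$\tilde q_t=q$. In both cases $\tilde p_t\le K(a)p$ and $\tilde q_t\le K(b)q$,
and, using (F1) and (F2),
\begin{equation}\label{trunc}
 |m(\tilde p_t)-m(p_t)|\le4\gamma_t,\quad |m(\tilde q_t)-m(q_t)|\le4\gamma_t,
 \quad F(\tilde p_t,\tilde q_t)\le F_t+2\gamma_t .
\end{equation}

\emph{Case 1: $\E F_t\le1/(1+\ee)$ for some $t\in[0,1]$.} By \eqref{gain} and
\eqref{trunc},
\[ \E\,\Phi_{(1+\ee)\rho}(\tilde p_t,\tilde q_t)\ge P(p,q)-\rho-O(\eta). \]
Some outcome therefore satisfies (I).

\emph{Case 2: otherwise.} Now $\E F_t\ge1-\ee$ for all $t$. By (F1),
$\E\tr\Sigma(p_t)\ge2\E F_t-1\ge1-2\ee$. So \eqref{mart} gives
\[ \E|m(p_1)|^2\ge ad\int_0^1\E\tr\bigl(\Sigma(p_t)^2\bigr)dt
   \ge a\int_0^1\bigl(\E\tr\Sigma(p_t)\bigr)^2dt\ge(1-4\ee)a . \]
Likewise $\E|m(q_1)|^2\ge(1-4\ee)b$. Let $\rho'$ be as in (II), and let
\[ \Psi(\xi,\zeta)=\ip\xi\zeta+\tfrac\rho2\bigl(|\xi|^2+|\zeta|^2\bigr). \]
By these two estimates, \eqref{gain} and \eqref{trunc}, some outcome
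$(\tilde p,q')$ of $(\tilde p_1,\tilde q_1)$ satisfies
\[ \Psi(m(\tilde p),m(q'))\ge P(p,q)+\rho'-\rho-O(\eta). \]
Let $h=m(q')+\rho\,m(\tilde p)$ be the gradient of $\Psi$ in $\xi$ at this
point. Choose $H=\{x\in\Pi:\ip hx\ge s\}$ with $p(H)=1/K(a)$. If $\ip h\cdot$
is constant on $\Pi$, choose instead any half-space of that measure. Put
$p'=p_H$.

Since $\tilde p\le K(a)p$, the signed measure $p'-\tilde p$ is nonnegative on
$H$ and nonpositive off $H$. Hence $\ip h{m(p')}\ge\ip h{m(\tilde p)}$. As
$\Psi$ is convex in $\xi$, replacing $\tilde p$ by $p'$ does not decrease
$\Psi$. Finally, (F1) and $\rho'\ge\rho$ give
\[ \Phi_{\rho'}(p',q')\ge\Psi(m(p'),m(q'))-\rho'\ge P(p,q)-\rho-O(\eta).
   \qedhere \]
\end{proof}

Lemma \ref{step} starts from $P-\rho$ rather than $P-\rho F$. To iterate it, we
pass to large subsets on which $F$ can be replaced by a product of radii.

\begin{Lem}\label{shell}
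Let $p,q$ be probability measures on $\Ball$, let $0<\rho\le2$, and assume
$\Phi_\rho(p,q)\ge\tau$. There are sets $A,B$ with $p(A),q(B)\ge\eta^4$, maps
$u,v$ as in {\rm(F3)} with $\sigma:=rs$, a real number $c$, and a set
$S\supset A$ that is a closed slab or $\R^d$, such that
$u(A),v(B)\subset\Ball$ and
\begin{equation}\label{approx}
 0\le\ip xy-c-\sigma\ip{u(x)}{v(y)}\le2\eta\qquad(x\in S,\ y\in B).
\end{equation}
In addition we may require whichever one we wish of
\[ \text{\rm(a)}\ \ P(p_A,q_B)-\rho\sigma\ge\Phi_\rho(p,q)-42\eta,\qquad
   \text{\rm(b)}\ \ c-\rho\sigma\ge\Phi_\rho(p,q)-42\eta . \]
\end{Lem}

\begin{proof}
Let $\xi=m(p)$ and $\zeta=m(q)$, and choose $T$ attaining $F=F(p,q)$ to within
$\eta$. Let $r(x)^2$ be the least multiple of $\eta$ strictly greater than
$|T(x-\xi)|^2$. Let $c_1(x)$ be $\ip x\zeta$ rounded down to a multiple of
$\eta$. Define $s(y)^2$ and $c_2(y)$ in the same way from
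$|T^{-\top}(y-\zeta)|^2$ and $\ip\xi y$.

Let $A$ be a level set of $(r,c_1)$ and $B$ a level set of $(s,c_2)$, chosen
independently with probabilities $p(A)$ and $q(B)$. They determine $u,v,\sigma$.
Put $c=c_1+c_2-\ip\xi\zeta$ and $S=\{x:c_1\le\ip x\zeta\le c_1+\eta\}$. Then
\eqref{approx} follows from the identity
\[ \ip xy=\ip x\zeta+\ip\xi y-\ip\xi\zeta+\ip{x-\xi}{y-\zeta}. \]
We have $\E\sigma\le\frac12\E(r^2+s^2)\le F+2\eta$. Also
$\E P(p_A,q_B)=P(p,q)$ and $\E c\ge P(p,q)-2\eta$. So the left side $Y$ of
(a), or of (b), satisfies $\E Y\ge\Phi_\rho(p,q)-6\eta$ and $Y\le3$.

Since $\E r^2\le3$, the level sets with $r^2>1/\eta$ have total measure at most
$3\eta$. At most $3\eta^{-3}$ other level sets meet $\Ball$. Hence
$p(A)<\eta^4$ has probability at most $6\eta$, and the same holds for $B$. The
outcomes with $p(A),q(B)\ge\eta^4$ thus contribute at least
$\Phi_\rho(p,q)-42\eta>0$ to $\E Y$. On one of them, $Y$ is at least this
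large.
\end{proof}

\section{Many disjoint cells}

A \emph{cutting tree} on $\Pi$ is a finite rooted binary tree in which the two
edges leaving each internal node are labelled by the two closed half-spaces of
$\Pi$ bounded by some hyperplane of $\Pi$. The \emph{cell} of a leaf is the
intersection of $\Pi$ with the labels on its path from the root. Cells of
distinct leaves meet in a null set for every measure diffuse on $\Pi$.

Let $p,q$ be probability measures, with $p$ diffuse on $\Pi$. A
\emph{$(K,L,W)$-splitting} of $(p,q)$ consists of a cutting tree, finitely many
pairs $(p_j,q_j)$ of probability measures called \emph{pieces}, and weights
$\pi_j>0$ with sum $1$. We require that the pieces be attached to distinct
leaves, that $p_j$ be carried by the cell of its leaf, and that
\[ p_j\le Kp,\qquad q_j\le Lq,\qquad
   \sum_j\pi_jp_j\le Wp,\qquad\sum_j\pi_jq_j\le Wq . \]
Splittings compose. If every piece has a $(K',L',W')$-splitting, then grafting
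the trees and multiplying the weights gives a $(KK',LL',WW')$-splitting of
$(p,q)$. The depths at most add.

\begin{Lem}\label{round}
Let $p,q$ be probability measures on $\Ball$, with $p$ diffuse on $\Pi$. Let
$\tau\le\rho\le2$, $\Phi_\rho(p,q)\ge\tau$ and $a\ge b>0$. Put $K=K(a)$ and
$L=K(b)$. There is a splitting of $(p,q)$ of depth at most $K$ whose pieces all
satisfy
\begin{equation}\label{keep}
 \Phi_{\rho'}(p_j,q_j)\ge\Phi_\rho(p,q)-O(\eta/\tau),
\end{equation}
and which has one of two types.
\begin{itemize}
\item Type I: $\rho'$ is as in Lemma \ref{step}(I), and the parameters are
$(\eta^{-6}K,\eta^{-6}K,\eta^{-6}K)$.
\item Type II: $\rho'$ is as in Lemma \ref{step}(II), and the parameters are
$(\eta^{-6}K,\eta^{-6}L,\eta^{-6})$.
\end{itemize}
\end{Lem}

\begin{proof}
Apply Lemma \ref{shell}(a). It gives $\rho\sigma\le1$, so $\sigma\le1/\tau$.
Put $p^{(0)}=p_A$, $q^{(0)}=q_B$ and $J=\lceil\eta K\rceil\le K$. For
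$j=0,\dots,J-1$ we shall have probability measures $p^{(j)},q^{(j)}$ with
\begin{equation}\label{resid}
 p_A\ge(1-1/K)^jp^{(j)}\ge(1-\eta)p^{(j)},\qquad
 q_B\ge(1-1/K)^jq^{(j)}\ge(1-\eta)q^{(j)} .
\end{equation}
These inequalities imply
$P(u_*p^{(j)},v_*q^{(j)})\ge P(u_*p_A,v_*q_B)-4\eta$.

Apply Lemma \ref{step} to $(u_*p^{(j)},v_*q^{(j)})$ and pull the result back by
$u$ and $v$. This gives $p_j\le Kp^{(j)}$, $q_j\le Lq^{(j)}$ and $\rho'$. By
\eqref{approx} and (F3),
\begin{align*}
 \Phi_{\rho'}(p_j,q_j)&\ge c+\sigma\,\Phi_{\rho'}(u_*p_j,v_*q_j)\\
 &\ge c+\sigma P(u_*p_A,v_*q_B)-\rho\sigma-O(\sigma\eta)\\
 &\ge P(p_A,q_B)-\rho\sigma-O(\eta/\tau).
\end{align*}
So \eqref{keep} holds. By \eqref{resid}, $p_j\le2\eta^{-4}Kp$ and
$q_j\le2\eta^{-4}Lq$.

If alternative (I) occurs, we stop. The single piece $(p_j,q_j)$, with the
trivial tree, is a splitting of type I.

Otherwise $p_j$ is $p^{(j)}$ conditioned on a half-space $H_j$ of
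$p^{(j)}$-measure $1/K$. We put
\[ p^{(j+1)}=\frac{p^{(j)}-p_j/K}{1-1/K},\qquad
   q^{(j+1)}=\frac{q^{(j)}-q_j/K}{1-1/K}. \]
These are probability measures because $L\le K$, and they satisfy \eqref{resid}
if $j+1<J$. Note that $p^{(j+1)}$ is $p^{(j)}$ conditioned on the complement of
$H_j$.

Suppose that (II) occurs $J$ times. Take the tree that cuts off
$H_0,\dots,H_{J-1}$ in turn. Then $p_j$ is carried by the cell cut off by
$H_j$. Take $\pi_j=1/J$. The recursion gives
\[ p_A\ge\sum_{j<J}\frac1K\Bigl(1-\frac1K\Bigr)^jp_j
   \ge\frac\eta2\sum_{j<J}\pi_jp_j , \]
and likewise for $q_B$. Since $p_A\le\eta^{-4}p$ and $q_B\le\eta^{-4}q$, this
is a splitting of type II.
\end{proof}

At the end of the iteration we shall replace a ball by a polytope with few
facets.

\begin{Lem}\label{poly}
For every probability measure $p$ on $\Ball$ there is a polytope
$Q\subset(1+\ee)\Ball$, defined by at most $e^{\sqrt d}$ inequalities, with
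$p(Q)\ge\frac12$.
\end{Lem}

\begin{proof}
Let $\lambda=1/\ee=d^{1/4}$ and $k=\lfloor e^{\lambda^2/2}/4\rfloor$. Take
independent standard Gaussian vectors $g_1,\dots,g_k$ and let
$Q=\{x:\ip{g_i}x\le\lambda\text{ for all }i\}$. Each point of $\Ball$ lies
outside $Q$ with probability at most $\frac14$. So $p(Q)\ge\frac12$ with
probability at least $\frac12$.

Fix a $d^{-2}$-net of the unit sphere with at most $(3d^2)^d$ points. For a net
point $\theta$, the Gaussian tail estimate gives
\[ \Pr\bigl(\max_i\ip{g_i}\theta<\lambda-\tfrac12\bigr)
   \le\exp\bigl(-c\,e^{\lambda/2}/\lambda\bigr) \]
with an absolute constant $c>0$. Also $\Pr(\max_i|g_i|>d)\le2dke^{-d/2}$. Hence,
with probability $1-o(1)$, every unit vector $\theta$ satisfies
\[ \max_i\ip{g_i}\theta\ge\lambda-\tfrac12-\tfrac1d\ge\lambda/(1+\ee). \]
This implies $Q\subset(1+\ee)\Ball$.
\end{proof}

\begin{Prop}\label{core}
There is $M=\exp(O(d^{3/4}\log^2d))$, depending only on $d$, with the following
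property. Let $\ee\le\alpha\le\frac12$ and $\beta=1-\alpha$. Let $p,q$ be
probability measures on $\Ball$, with $p$ diffuse on $\Pi$, $q$ finitely
supported, and $P(p,q)\ge d^{-6}$. Call a cell $\mathcal C$ \emph{good for $y$}
if
\[ p(\mathcal C)\ge\alpha^{d/2}/M,\qquad\mathcal C\subset[-1,1]^d,\qquad
   \ip xy\ge\tau\ \text{ for all }x\in\mathcal C . \]
Then there are a cutting tree on $\Pi$ of depth at most $M$ and a set $Y$ with
$q(Y)\ge1/M$ such that, for each $y\in Y$, the cells good for $y$ have total
$p$-measure at least $\beta^{d/2}/M$.
\end{Prop}

\begin{proof}
\emph{The schedule.} Let $n=\lceil\sqrt d\,\rceil$ and
$\delta=n^{-1}\log(1/\alpha)$. Then $\delta\le d^{-1/2}\log d\le\ee$. For
$0\le i\le n$, define $s_i,x_i,y_i,\rho_i$ by
\[ x_i=e^{-i\delta}=1-\beta s_i,\qquad y_i=1-\alpha s_i,\qquad
   \rho_i=s_i\sqrt{\frac{\alpha\beta}{x_iy_i}} . \]
Thus $s_0=\rho_0=0$ and $s_n=\rho_n=1$. For $i<n$ put
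$b_i=\log(y_i/y_{i+1})$, so that $\sum_ib_i=\log(1/\beta)$. We have
\[ e^\delta-1=\frac{\beta(s_{i+1}-s_i)}{x_{i+1}},\qquad
   e^{b_i}-1=\frac{\alpha(s_{i+1}-s_i)}{y_{i+1}} . \]
Since $\alpha\le\beta$, it follows that $0<b_i\le\delta$. Using
$e^t-1\le(1+\ee)t$ for $0\le t\le\ee$, we also get
\begin{equation}\label{sched}
\begin{split}
 \rho_{i+1}&=\rho_ie^{(\delta+b_i)/2}+\sqrt{(e^\delta-1)(e^{b_i}-1)}\\
 &\le\rho_i+(1+\ee)\Bigl(\sqrt{\delta b_i}+\rho_i\frac{\delta+b_i}2\Bigr).
\end{split}
\end{equation}

\emph{The iteration.} Let $\kappa=1+7\ee$, so that
$\kappa(1-4\ee)\ge(1+\ee)^2$. Each current piece carries a number $\rho$ and a
counter $i$. We start with $(p,q)$, $\rho=\tau$ and $i=0$. To each piece with
$\rho<1+\ee$ we apply Lemma \ref{round} with $a=\kappa\delta$ and
$b=\kappa b_i$. The new pieces carry $\rho'$. Their counter is $i$ after a
round of type I and $i+1$ after a round of type II.

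By \eqref{sched} and the choice of $\kappa$, the inequality
$\rho\ge(1+\ee)\rho_i$ is preserved. So each branch has at most $n$ rounds of
type II. A round of type I multiplies $\rho$ by $1+\ee$, and $\rho$ never
decreases. So each branch has $O(d^{1/4}\log d)$ rounds of type I.

Initially $\Phi_\tau(p,q)\ge d^{-6}-\tau\ge3\tau$. The total loss in
\eqref{keep} along a branch is $O(\sqrt d\,\eta/\tau)$, which is less than
$\tau$. Hence Lemma \ref{round} always applies, and every final piece satisfies
$\Phi_{1+\ee}\ge2\tau$.

For $0<t\le\delta$ we have
\[ \log\bigl(\eta^{-6}K(\kappa t)\bigr)=\tfrac12td+O(d^{1/4}\log d)
   =O(\sqrt d\log d). \]
Along a branch, the rounds of type I therefore contribute $O(d^{3/4}\log^2d)$
to the logarithm of each parameter. The rounds of type II contribute at most
$\frac d2\log\frac1\alpha$, $\frac d2\log\frac1\beta$ and $0$ respectively,
plus $O(d^{3/4}\log d)$. The total depth is $\exp(O(\sqrt d\log d))$.

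\emph{Trimming.} Let $(\bar p,\bar q)$ be a final piece. Apply Lemma
\ref{shell}(b) to it with $\rho=1+\ee$, so that $c-(1+\ee)\sigma\ge\tau$. Apply
Lemma \ref{poly} to $u_*\bar p_A$ and put
\[ \mathcal D=\Pi\cap S\cap u^{-1}(Q)\cap[-1,1]^d . \]
Then $\bar p(\mathcal D)\ge\eta^4/2$. By \eqref{approx}, $\ip xy\ge\tau$ for
all $x\in\mathcal D$ and $y\in B$. The set $\mathcal D$ is a cell of a cutting
tree of depth at most $e^{\sqrt d}+2d+2$. With this tree, the single piece
$(\bar p_{\mathcal D},\bar q_B)$ is a splitting of $(\bar p,\bar q)$ with all
parameters at most $2\eta^{-4}$.

\emph{Conclusion.} Compose all these splittings. For a suitable
$W=\exp(O(d^{3/4}\log^2d))$ we obtain a
$(W\alpha^{-d/2},W\beta^{-d/2},W)$-splitting of $(p,q)$ of depth at most $W$.
Let $(p_j,q_j)$, $\pi_j$ and $\mathcal C_j$ be its pieces, their weights and
their cells. Each $\mathcal C_j$ lies in $[-1,1]^d$. Since
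$p_j(\mathcal C_j)=1$,
\[ p(\mathcal C_j)\ge\alpha^{d/2}/W\qquad\text{and}\qquad
   p(\mathcal C_j)\ge\pi_j/W . \]
Take $M=2W^2$. Then $\mathcal C_j$ is good for every $y$ in the support of
$q_j$.

On the support of $q$, let $g_j=dq_j/dq\le W\beta^{-d/2}$ and
$g=\sum_j\pi_jg_j\le W$. As $\int g\,dq=1$, the set $Y=\{g\ge\frac12\}$ has
$q(Y)\ge1/(2W)$. For $y\in Y$,
\[ \sum_{j:\,g_j(y)>0}p(\mathcal C_j)\ge\frac1W\sum_{j:\,g_j(y)>0}\pi_j
   \ge\frac{\beta^{d/2}g(y)}{W^2}\ge\frac{\beta^{d/2}}M . \qedhere \]
\end{proof}

\section{Proof of Theorem \ref{main}}

We need two more lemmas. The first makes the measures exactly equal.

\begin{Lem}\label{equal}
Let $\omega$ be a finite measure diffuse on $\Pi$. Let $V\subset\Pi$ be a
convex polyhedron such that $N\omega(V)$ is a positive integer. Given a cutting
tree of depth at most $D$, one can partition $V$ into convex polyhedra of
measure $1/N$ so that each cell $\mathcal C$ of the tree contains at least
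$N\omega(\mathcal C\cap V)-D$ of them.
\end{Lem}

\begin{proof}
We use induction on $D$. If the tree is trivial, cut $V$ by parallel
hyperplanes. Otherwise let $\{h=t\}$ be the hyperplane at the root, and let
$m_-=\omega(V\cap\{h\le t\})$. If $Nm_-\le1$, put $t_-=-\infty$. If not, choose
$t_-<t$ with
\[ N\omega(V\cap\{h\le t_-\})=\lceil Nm_-\rceil-1 . \]
Define $t_+>t$ symmetrically. The middle part $V\cap\{t_-\le h\le t_+\}$ has
measure a positive multiple of $1/N$, and we cut it by parallel hyperplanes.
Each side of $\{h=t\}$ loses measure at most $1/N$ to the middle part. Apply
the induction hypothesis to each nonempty outer part, with the corresponding
subtree.
\end{proof}

The second lemma provides the apex.

\begin{Lem}\label{apex}
Let $\mu$ be a mass on $\R^d$. After an affine change of coordinates, there is
a Borel map $\varphi:\R^d\to\Ball$, with $\varphi(x)$ a positive multiple of
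$x$, such that
\[ \int\varphi\,d\mu=0,\qquad\int\varphi\varphi^\top d\mu=\vartheta I
   \quad\text{for some }\vartheta\ge\frac1{d+1}. \]
If $\mu$ has a center of symmetry, it can be taken as the new origin.
\end{Lem}

\begin{proof}
We first recall radial isotropic position \cite{Ty,Fo}, with a proof. Let $\nu$
be a probability measure on $\R^n$ that vanishes on linear hyperplanes. We
claim that for some $T\in GL_n$ the vector $Tz/|Tz|$, with $z\sim\nu$, has
second moment matrix $I/n$.

We may assume that $\nu$ lives on the unit sphere. By compactness there is
$c\in(0,1)$ with $\nu\{|\ip ze|<c\}\le1/(2n)$ for all unit vectors $e$. If
$\det T=1$, then $|Tz|\ge\|T\|^{1-n}$, and also $|Tz|\ge\|T\|\,|\ip ze|$ for a
top right singular vector $e$. Hence
\[ \int\log|Tz|\,d\nu\ge\tfrac12\log\|T\|+\log c . \]
So the integral attains its minimum on $\{\det T=1\}$. Differentiating along
$e^{tA}T$ at a minimizer, for all symmetric traceless $A$, proves the claim.

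If $\mu$ is symmetric about $0$, apply the claim to $\mu$. Use $Tx$ as the new
coordinate and $Tx/|Tx|$ as $\varphi$, with $\varphi(0)=0$.

In general, apply the claim to the law of $(1,x)\in\R^{d+1}$. Put
$w(x)=1/|T(1,x)|$ and $o=\int wx\,d\mu/\int w\,d\mu$; both integrands are
bounded. Let $\mathrm{pr}$ be the orthogonal projection onto
$(T(1,o))^\perp$, which we identify isometrically with $\R^d$. Put
\[ \varphi(x)=w(x)\,\mathrm{pr}\,T(1,x)=w(x)\,\mathrm{pr}\,T(0,x-o). \]
This map takes values in $\Ball$, has mean zero, and has second moment matrix
$I/(d+1)$. The affine map $x\mapsto\mathrm{pr}\,T(0,x-o)$ is invertible, and we
use it as the new coordinate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use the coordinates of Lemma \ref{apex} and take $o=0$. With $M$ from
Proposition \ref{core}, put
\[ R=\lceil d^9M\rceil,\qquad\Lambda_0=4d^6RM^2 . \]
We prove the theorem for $\alpha\ge\ee$, with $\Lambda_0$ in place of
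$\Lambda$. For $\alpha<\ee$ it then follows from the case $\alpha=\ee$, with
any $\Lambda\ge e^{\ee d}\Lambda_0$, because $(1-\ee)^{d/2}\ge e^{-\ee d}$. So
let $\ee\le\alpha\le\frac12$, $\beta=1-\alpha$ and
$N\ge\Lambda_0\alpha^{-d/2}$. It suffices to consider the half-spaces
$\{\ip\cdot y\ge0\}$ with $|y|=1$.

\emph{Step 1: an initial correlation.} For each unit vector $y$ choose a signed
coordinate vector $e=e(y)$ with $\ip ey\ge d^{-1/2}$. Then
\begin{equation}\label{corr}
 \int\frac{1+\ip e\varphi}2\,\ip\varphi y\,d\mu=\frac\vartheta2\ip ey\ge d^{-2}.
\end{equation}
In particular, every half-space through $0$ has measure at least $d^{-2}$.

Let $\gamma=d^{-3}$. For $x\ne0$ and a uniformly random unit vector $g$, we
have $\Pr(|\ip xg|\le\gamma|x|)\le\gamma\sqrt d$. So we can fix $g$ such that
$U=\{x:|\ip xg|>\gamma|x|\}$ has $\mu(U)\ge1-d^{-5/2}$. For $x\notin g^\perp$
put $z(x)=\gamma x/|\ip xg|$. This is the radial projection onto the two
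hyperplanes $\Pi_\pm=\{\ip\cdot g=\pm\gamma\}$. On $U$ we have
$\gamma\le|z|\le1$. Hence the weights
\[ w_e=\mathbf 1_U\,\frac{1+\ip e\varphi}2\,\frac{\gamma|\varphi|}{|z|} \]
lie in $[0,1]$, and \eqref{corr} gives
\begin{equation}\label{corr2}
 \int w_{e(y)}\ip zy\,d\mu\ge\gamma(d^{-2}-d^{-5/2})\ge\tfrac12d^{-5}.
\end{equation}

\emph{Step 2: wedges.} Project orthogonally onto a two-dimensional subspace
containing $g$, and measure the polar angle there from a direction orthogonal
to $g$. Under $\mu$ this angle has no atoms. As $N\ge R$, we can divide
$[0,2\pi]$ into $R$ intervals so that each of the corresponding closed wedges
of $\R^d$ has measure $\lfloor N/R\rfloor/N$ or $\lceil N/R\rceil/N$. These
measures lie in $[1/(2R),2/R]$. Since $2/R<d^{-2}$, no wedge contains a
half-space. So every wedge is a convex polyhedral cone. All but at most one of
them lie on one side of $g^\perp$; declare those \emph{available}.

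\emph{Step 3: treating all normals.} Take a $d^{-8}$-net of the unit sphere
with at most $(3d^8)^d$ points. We treat its points in stages. Each stage uses
up one available wedge and treats at least a fraction $1/(2dM)$ of the
untreated points. So at most $d^3M$ stages are needed. During these stages the
unavailable wedges have total measure at most
$2(d^3M+1)/R\le\frac14d^{-5}$.

At a given stage, let $e$ be the most frequent value of $e(y)$ among the
untreated points. Let $q$ be the uniform measure on the untreated points with
$e(y)=e$. Average \eqref{corr2} over $q$ and remove the unavailable wedges. The
remaining integral is at least $\frac14d^{-5}\ge d^{-6}$. So some available
wedge $V$ satisfies
\[ \int_Vw_e\ip z{m(q)}\,d\mu\ge d^{-6}\mu(V). \]
Let $\Pi\in\{\Pi_+,\Pi_-\}$ be the hyperplane on the side of $V$, and put
\[ \omega=z_*(\mu|_V),\qquad Z=\int_Vw_e\,d\mu,\qquad p=Z^{-1}z_*(w_e\mu|_V). \]
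Then $d^{-6}\mu(V)\le Z\le\mu(V)$. Both $\omega$ and $p$ are diffuse on $\Pi$,
and $p$ is a probability measure on $\Ball$. Moreover,
\begin{equation}\label{dom}
 P(p,q)\ge d^{-6},\qquad\omega\ge Zp\ge\frac p{2d^6R}.
\end{equation}
Proposition \ref{core} gives a cutting tree and a set $Y$, which we may take
inside the support of $q$. Declare the points of $Y$ treated. They form at
least a fraction $1/(2dM)$ of the untreated points, as required.

Apply Lemma \ref{equal} to $\omega$, to $V\cap\Pi$ and to this tree. The closed
cones over the resulting polyhedra partition $V$ into convex polyhedral cones
of $\mu$-measure $1/N$. When all net points have been treated, cut each
remaining wedge into subwedges of measure $1/N$. This completes the
equipartition.

\emph{Step 4: counting.} Let $y'$ be a unit vector and $y$ a net point with
$|y-y'|\le d^{-8}$. Consider the stage at which $y$ was treated, and a cell
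$\mathcal C$ good for $y$. For $x\in\mathcal C$,
\[ \ip x{y'}\ge\tau-\sqrt d\,d^{-8}>0 . \]
By \eqref{dom}, $N\omega(\mathcal C)\ge N\alpha^{d/2}/(2d^6RM)\ge2M$. The tree
has depth at most $M$, so $\mathcal C$ contains at least
$N\omega(\mathcal C)/2$ of the polyhedra. Summing over the good cells and using
\eqref{dom} again, we find that $\{\ip\cdot{y'}\ge0\}$ contains at least
\[ \frac N2\cdot\frac1{2d^6R}\cdot\frac{\beta^{d/2}}M
   \ \ge\ \Lambda_0^{-1}\beta^{d/2}N \]
of the cones.
\end{proof}

\section{Consequences and sharpness}

Let $\sigma_d$ be the uniform probability measure on $S^d$. Suppose that
$A,B\subset S^d$ are nonempty closed sets with $\ip xy\le0$ on $A\times B$.
Then
\begin{equation}\label{iso}
 (2\sigma_d(A))^{2/d}+(2\sigma_d(B))^{2/d}\le1 .
\end{equation}
To see this we follow \cite{RS}. Let $h(t)$ be the measure of a cap of angular
radius $t$, and write $\sigma_d(A)=h(t)$ with $t\le\pi/2$. The spherical
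isoperimetric inequality says that, among sets of given measure, caps have the
smallest neighborhoods of each radius. As $B$ misses the open
$\pi/2$-neighborhood of $A$, we get $\sigma_d(B)\le h(\pi/2-t)$. Next, $h(t)$
is proportional to
\[ \int_0^t\sin^{d-1}s\,ds
   =\sin^dt\int_0^1\frac{w^{d-1}\,dw}{\sqrt{1-w^2\sin^2t}} . \]
So $2h(t)/\sin^dt$ increases on $(0,\pi/2]$ to the value $1$. Hence
$2\sigma_d(A)\le\sin^dt$ and $2\sigma_d(B)\le\cos^dt$, which proves
\eqref{iso}.

\begin{proof}[Proof of Theorem \ref{Ndk}]
For the upper bound, apply Theorem \ref{main} with $\alpha=1/(1+k^{2/d})$ and
$N=\lceil\Lambda\alpha^{-d/2}\rceil$. Every hyperplane bounds a closed
half-space containing $o$. So it avoids at least
$((1-\alpha)/\alpha)^{d/2}=k$ parts.

For the lower bound, identify $\R^d$ with an open hemisphere of $S^d$ by
$x\mapsto(1,x)/|(1,x)|$, and let $\mu$ correspond to $2\sigma_d$. This mass has
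a smooth positive density. A uniformly random $y\in S^d$ almost surely defines
a hyperplane of $\R^d$. This hyperplane avoids a convex part exactly when
$\ip\cdot y$ or $\ip\cdot{-y}$ is nonpositive on that part. By \eqref{iso}, a
part of measure $1/N$ is avoided with probability at most
$(1-N^{-2/d})^{d/2}$. If every hyperplane avoids $k$ of the $N$ parts, then
\[ k\le N(1-N^{-2/d})^{d/2}=(N^{2/d}-1)^{d/2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{rect}]
After transposing, we may assume $\alpha\le\frac12$. Take $2m$ balls centered
at the points $\pm x_i$, so small that none meets a hyperplane $y_j^\perp$.
Give them equal radii, and let $\mu$ be the average of their uniform measures.
This mass is symmetric about $0$. Apply Theorem \ref{main} with $o=0$ and
$N=\lceil\Lambda\alpha^{-d/2}\rceil\le2\Lambda\alpha^{-d/2}$.

By averaging, some cone lies in $\{\ip\cdot{y_j}\ge0\}$ for at least
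$\Lambda^{-1}(1-\alpha)^{d/2}n$ indices $j$. This cone meets at least $2m/N$ of
the balls. So there is a sign $s$ such that it meets the ball around $sx_i$ for
at least $m/N$ indices $i$. For all these $i$ and $j$ we have
$s\ip{x_i}{y_j}>0$.
\end{proof}

The exponents in Corollary \ref{rect} are optimal. Take generic sets $\{x_i\}$
and $\{y_j\}$ that equidistribute on $S^{d-1}$, and pass to Hausdorff limits of
the row and column sets of constant submatrices. By \eqref{iso}, the limiting
fractions $a$ of rows and $b$ of columns satisfy
$(2a)^{2/(d-1)}+(2b)^{2/(d-1)}\le1$.

\end{document}
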